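\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[centering,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\la{\lambda}
\def\ep{\epsilon}
\def\Fc{\mathcal F}
\def\Ec{\mathcal E}
\def\Vc{\mathcal V}
\def\Wc{\mathcal W}
\def\Js{\mathsf J}
\def\cb{\mathbf c}
\def\gl{\mathfrak{gl}}
\def\Waff{W_{\mathrm{aff}}}
\def\const{\mathrm{const}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
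\newcommand{\ha}[1]{\langle#1\rangle}

\begin{document}

\title{On $b$\,-Whittaker functions for arbitrary root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the $b$\,-Whittaker functions of the modular $q$\,-deformed open Toda system attached to an arbitrary reduced root system, for every $b>0$. We prove that they are entire and Weyl-invariant in the spectral variable, and that the corresponding integral transform is unitary with respect to the Sklyanin measure. This extends the theorem of Schrader and Shapiro from type $A$ to all types, including the exceptional and the non-simply-laced ones. In place of Baxter operators and explicit integral formulas, we use the scattering theory of the Dehn twist operator.
\end{abstract}

\maketitle

\section{Introduction}

The open Toda chain can be attached to any root system, and Kostant \cite{Kos79} identified its eigenfunctions with the Whittaker functions of the corresponding semisimple Lie group. Its spectral theory is understood in the same generality, see \cite{Sem94, Wal26}. A $q$-deformation of the chain also exists in every type, by the work of Etingof \cite{Eti99} and Sevostyanov \cite{Sev99}. When $q=e^{\pi ib^2}$ with $b>0$, the deformed Hamiltonians are symmetric operators in $L^2$, and they come with a second family in which $b$ is replaced by $b^{-1}$. The joint eigenfunctions of the two families, the \emph{$b$\,-Whittaker functions}, were found for $\gl_n$ by Kharchev, Lebedev, and Semenov-Tian-Shansky \cite{KLS02}.

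The unitarity of the resulting transform was proved by Kashaev \cite{Kas01} in rank one, see also \cite{FT15}, and by Schrader and Shapiro \cite{SS18} for $\gl_n$. A related result for the modular {\it XXZ} chain is given in \cite{DKM18}. The proofs in higher rank rest on a recursion in $n$ with explicit integral kernels. To our knowledge, no such Plancherel theorem has been available outside type $A$. The following theorem, which is our main result, supplies it for all types and all $b>0$.

Let $R$ be a root system spanning a Euclidean space $V$, with Weyl group $W$ and open dominant chamber $C$. The remaining notation is introduced in Sections~\ref{sect-prelim}--\ref{sect-wave}. In particular, a tilde denotes the passage from $(R,b)$ to $(R^\vee,b^{-1})$.

\begin{theorem}
\label{main-thm}
Let $R$ be an irreducible reduced root system, and let $b>0$. There is a function $\Psi_\la(x)$, entire and $W$-invariant in $\la\in V_\C$, meromorphic in $x\in V_\C$ and regular for real $x$, with the following properties.
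\begin{enumerate}
\item The transform defined on the space $\Fc$ of test functions by
$$
\Wc[f](\la)=\int_V f(x)\overline{\Psi_\la(x)}\,dx
$$
extends to a unitary equivalence $L^2(V)\to L^2(V,m(\la)d\la)^W$, where
$$
m(\la)=\frac1{|W|}\prod_{\alpha>0}4\sinh\big(\pi b(\alpha,\la)\big)\sinh\big(\pi b^{-1}(\alpha^\vee,\la)\big).
$$
\item On $\Fc$, the transform $\Wc$ intertwines the Toda Hamiltonians $H_j$, $\tilde H_j$ and the Dehn twist $D$ with multiplication by the fundamental orbit sums $h_j$, $\tilde h_j$ and by $e^{-\pi i(\la,\la)}$ respectively. As a function of $\la$, the kernel satisfies the dual Toda equations
$$
M_\mu\Psi_\la(x)=e^{2\pi b(\mu,x)}\Psi_\la(x)
$$
for all dominant weights $\mu$, together with their modular duals.
\item On $C$ we have $\Wc[f]=\overline{\cb}\cdot\Omega^*f$, where $\Omega$ is the wave operator of $D$ and $\cb$ is the product~\eqref{c-def} of quantum dilogarithms. This determines $\Psi$. For almost every $b$, we have the convergent expansion
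$$
\Psi_\la(x)=\sum_{w\in W}\cb(w\la)\,e^{2\pi i(w\la,x)}J(w\la,x)\tilde J(w\la,x)
$$
whenever $\Re\la$ is regular and $\Re x$ lies far enough inside $C$.
\end{enumerate}
\end{theorem}

Thus the Toda Hamiltonians have commuting positive self-adjoint extensions, whose joint spectrum is simple and absolutely continuous. Reducible root systems and central factors are handled by taking tensor products. In type $A$, the Hamiltonians, the Dehn twist and the measure are those of \cite{SS18} with the centre of mass removed.

In type $A$, the Plancherel theorem is the analytic input in the decomposition of tensor products of positive representations \cite{FI13, SS17} and in the modular functor conjecture \cite{FG09, SS25}. The decomposition problem in other types is recorded as open in \cite{Ip20}. Theorem~\ref{main-thm} provides the spectral theorem that one expects to need there. We do not carry out the accompanying cluster-algebraic reductions, and so we make no claim about these problems themselves. Nor do we identify the graph closure of $\Fc$ with the Fock--Goncharov Schwartz space.

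Our starting point is that the Dehn twist
$$
D=\prod_{j}\varphi_{b_j}\big(-t_j(x)\big)^{-1}\cdot e^{-\pi i(p,p)}
$$
makes sense for any root system, and describes a particle that is periodically kicked away from the walls of $C$. Its wave operator $\Omega$ is an isometry for elementary reasons, and this is the orthogonality relation. In Section~\ref{sect-whit} we compute the kernel of $\Omega$ for generic $b$ by a reduction to rank one, in the manner of Harish-Chandra and Gindikin--Karpelevich, and continue it analytically in $\la$. In Section~\ref{sect-unit} we show that the dual Toda operators are symmetric on the image of $\Fc$. This forces the projection $\Omega\Omega^*$ to commute with an irreducible set of operators, and completeness follows. Our estimates are uniform in $b$, which lets us remove the genericity assumption at the end.

The algebra in Section~\ref{sect-Ham} is largely known in other normalizations. The recursion for the series $J$, and its relation to the Hamiltonians of \cite{Eti99, Sev99}, are due to Feigin, Feigin, Jimbo, Miwa, and Mukhin \cite{FFJMM09}. For $|q|<1$, the bispectral theory in all types is due to Cherednik \cite{Che09}, see also \cite{CO15}. Di Francesco and Kedem \cite{DFK21} developed the relation between the Dehn twist and the Gaussian in the classical types. We give direct proofs because we need precise control of poles at $|q|=1$. In type $A$, products of a $q$-series and its modular dual are familiar from gauge theory, see \cite{Sci16}. The description of difference operators by residues used in Section~\ref{sect-unit} comes from \cite{KK90, GKV97}, and was applied to the $\gl_n$ Toda chain in \cite{SS25}.

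\section{Root data and quantum dilogarithms}
\label{sect-prelim}

In this section we set up notation and recall the facts about rank one on which the rest of the paper depends. The letters $K$ and $\ep$ denote large and small positive constants, which may change from line to line.

\subsection{Root data}
We scale $R$ so that the numbers $d_\alpha=(\alpha,\alpha)/2$ are rational. We write $\alpha_1,\dots,\alpha_r$ and $\omega_1,\dots,\omega_r$ for the simple roots and fundamental weights, $Q$ and $P$ for the root and weight lattices, and $Q_+$ and $P_+$ for their positive cones. Put $\alpha^\vee=\alpha/d_\alpha$ and
$$
b_\alpha=b\sqrt{d_\alpha},\qquad t_\alpha(x)=(\alpha,x)/\sqrt{d_\alpha},\qquad q^k=e^{\pi ib^2k},\qquad q_\alpha=q^{d_\alpha}.
$$
A subscript $\alpha_j$ is shortened to $j$. For $\la\in V_\C$ and $\mu,\nu\in P$ we set
$$
z^\mu=e^{2\pi b(\mu,\la)},\qquad T_\nu F(\la)=F(\la-ib\nu),\qquad h_j=\sum_{\nu\in W\omega_j}z^\nu .
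$$
We regard $z$ as a point of the torus $\operatorname{Spec}\C[P]$. The functions $h_j$ generate $\C[P]^W$. For $\mu\in P_+$, let $N(\mu)$ be the set of points of $\mu+Q$ in the convex hull of $W\mu$.

\begin{notation}
Replacing $(R,b)$ by $(R^\vee,b^{-1})$ preserves $t_\alpha$ and inverts $b_\alpha$. We mark the result of this replacement by a tilde. Each statement below has a modular dual, which we use without further comment.
\end{notation}

\begin{lemma}
\label{vertex}
There is $\delta>0$ with the following property. For each $\xi\in V$ one can find $j$ and $\nu_0\in W\omega_j$ such that $(\xi,\nu_0-\nu)\ge\delta|\xi|$ for all $\nu\ne\nu_0$ in $N(\omega_j)\cup\{0\}$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is dominant. Choose $j$ maximizing $(\xi,\alpha_j)$, and take $\nu_0=\omega_j$. The vector $\omega_j-\nu$ is a nonnegative combination of simple roots, and it involves $\alpha_j$ because $(\omega_j,\omega_j-\nu)>0$.
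\end{proof}

\begin{defn}
We call $b$ \emph{generic} if $q$ and $\tilde q$ are transcendental, and if the bound
\beq
\label{generic}
\prod_{k=1}^n|1-q_\alpha^{2k}|\ge K^{-n},\qquad n\ge1,\quad \alpha\in R,
\eeq
holds along with its dual.
\end{defn}

For almost every $q_\alpha$ on the unit circle, the $n$-th root of the product in~\eqref{generic} tends to $1$, see \cite{HL46}. So almost every $b$ is generic. For generic $b$, the number $b^2$ is irrational and the group $bP+b^{-1}\tilde P$ is dense in $V$.

The group $\Waff=W\ltimes ibQ$ acts on $V_\C$ and on the torus. Its reflections are the maps $s\colon\la\mapsto s_\alpha\la+ibk\alpha$ with $k\in\Z$. For such $s$ we put $z_s=q_\alpha^{-2k}z^\alpha$, so that $s(z^\mu)=z^\mu z_s^{-(\mu,\alpha^\vee)}$. The components of the sets $\{z_s=1\}$ will be called \emph{root divisors}. A \emph{general} point of a variety is one outside a countable union of proper subvarieties.

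\begin{lemma}
\label{stab}
Let $b$ be generic, and let $\Gamma$ be an irreducible divisor in the torus.
\begin{enumerate}
\item The stabilizer in $\Waff$ of a general point of $\Gamma$ is $\{1,s\}$ if $\Gamma\subset\{z_s=1\}$, and is trivial if $\Gamma$ is not a root divisor.
\item Suppose that $z^{\alpha_j}$ is constant on $\Gamma$, and let $\mu\ne\nu$ be weights with $\mu-\nu\in Q$. At a general point of $\Gamma$, we have $T_\mu h=T_\nu h$ for all $h\in\C[P]^W$ if and only if $z^{\alpha_j}=q_j^{2k}$ and $\nu=s_j\mu+k\alpha_j$ for some $k\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nontrivial translations have no fixed points. Hence a nontrivial element fixing $\Gamma$ pointwise has a reflection as its linear part, and squares to $1$. It is therefore a reflection $s$, whose fixed locus is $\{z_s=1\}$. Part (2) follows from (1), since invariants separate $W$-orbits.
\end{proof}

\subsection{The non-compact quantum dilogarithm}
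Let $c_b=i(b+b^{-1})/2$, and let
$$
\varphi_b(t)=\exp\left(\frac14\int_{\R+i0}\frac{e^{-2ity}}{\sinh(yb)\sinh(yb^{-1})}\frac{dy}y\right).
$$
We use the following properties, see \cite{FKV01} or \cite[Section 2]{SS18}. The function $\varphi_b=\varphi_{1/b}$ is meromorphic and has modulus one on $\R$. Its poles and zeros are the points $\pm(c_b+ikb+ilb^{-1})$ respectively, with $k,l\ge0$. It satisfies
\beq
\label{func}
\varphi_b(t-ib/2)=(1+e^{2\pi bt})\varphi_b(t+ib/2),\qquad \varphi_b(t)\varphi_b(-t)=\varphi_b(0)^2e^{\pi it^2},
\eeq
and $\varphi_b(t)=1+O(e^{\ep\Re t})$ as $\Re t\to-\infty$ in any horizontal strip. For real $t$, the defining integral shows that the last estimate is locally uniform in $b$, and persists for $b$ in a complex neighbourhood of $\R_{>0}$. By~\eqref{func}, the functions $\varphi_b^{\pm1}\in L^\infty(\R)$ therefore depend holomorphically on such $b$.

\subsection{The $c$-function and the Sklyanin measure}
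We set
\beq
\label{c-def}
\kappa_b(t)=e^{-\pi ic_bt}\varphi_b(t+c_b),\qquad \cb_\alpha(\la)=\kappa_{b_\alpha}(t_\alpha(\la)),\qquad \cb=\prod_{\alpha>0}\cb_\alpha .
\eeq
The function $\kappa_b$ has poles at $ikb+ilb^{-1}$ for $k,l\ge0$, and zeros at the same points for $k,l\le-1$. All of them are simple when $b^2$ is irrational. From~\eqref{func} we get
\beq
\label{c-shift}
\frac{\kappa_b(t)}{\kappa_b(t-ib)}=\frac{iq^{1/2}}{1-e^{2\pi bt}},\qquad\qquad m=\frac{\Delta\tilde\Delta}{|W|}=\frac1{|W|\,|\cb|^2}\quad\text{on } V,
\eeq
where $\Delta=\prod_{\alpha>0}2\sinh(\pi b(\alpha,\la))\in\C[P]$. In particular, $\cb/T_\nu\cb$ is a rational function of $z^{\alpha_1},\dots,z^{\alpha_r}$, whose zeros and poles lie on root divisors.

\subsection{Test functions and the Dehn twist}
Let $p=\frac1{2\pi i}\nabla$ act in $L^2(V)$, and put
$$
X^\nu=e^{2\pi b(\nu,x)},\quad Y^\beta=X^{-\beta},\quad Y_j=Y^{\alpha_j},\quad Z^\mu=e^{2\pi b(\mu,p)},\quad e_\la(x)=e^{2\pi i(\la,x)}.
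$$
Then $Z^\mu f(x)=f(x-ib\mu)$ and $Z^\mu X^\nu=q^{-2(\mu,\nu)}X^\nu Z^\mu$. We write $\hat f(\la)=\int f\,\overline{e_\la}\,dx$, and denote the inverse Fourier transform by $\phi\mapsto\phi^\vee$.

Let $\Fc_\rho$ be the common domain of the operators $e^{2\pi((\xi,x)+(\eta,p))}$ with $|\xi|,|\eta|<\rho$. Equivalently, $f\in\Fc_\rho$ is holomorphic for $|\Im x|<\rho$, and $e^{2\pi(\xi,x)}f(x+i\eta)$ is bounded in $L^2$ locally uniformly in such $\xi,\eta$. Our space of \emph{test functions} is $\Fc=\bigcap_\rho\Fc_\rho$.

\begin{defn}
The \emph{Dehn twist} is the unitary operator
$$
D=\Phi^{-1}D_0,\qquad\text{where}\qquad \Phi(x)=\prod_{j=1}^r\varphi_{b_j}(-t_j(x)),\qquad D_0=\gamma(p),\qquad \gamma(\la)=e^{-\pi i(\la,\la)}.
$$
\end{defn}

Both $D$ and $\cb$ are unchanged by modular duality. Let $D_j=\varphi_{b_j}(-t_j(x))^{-1}D_0$, and write $\la^\perp$ for the component of $\la$ orthogonal to $\alpha_j$. The $\gl_2$ $b$\,-Whittaker function with parameter $b_j$ gives the function
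$$
\Psi^j_\la(x)=\zeta\, e_{\la^\perp}(x)\int_{\R-i0}\kappa_{b_j}\big(y+t_j(\la)/2\big)\,\kappa_{b_j}\big(y-t_j(\la)/2\big)\,e^{2\pi iyt_j(x)}dy,
$$
where $\zeta$ is defined by $\zeta\kappa_{b_j}(y)\sim(2\pi iy)^{-1}$ as $y\to0$. We quote from \cite{Kas01} and \cite[Section 8]{SS18} the distributional identity $D_j\Psi^j_\la=\gamma(\la)\Psi^j_\la$ for real $\la$. Moving the contour slightly up or down, we find
\beq
\label{rank1}
\Psi^j_\la(x)=\mathbf 1_{t_j(x)>0}\big(\cb_j(\la)e_\la(x)+\cb_j(s_j\la)e_{s_j\la}(x)\big)+O(e^{-\ep|t_j(x)|}),
\eeq
locally uniformly in real $\la$ with $t_j(\la)\ne0$.

\section{Quantum Toda Hamiltonians and their duals}
\label{sect-Ham}

Here we diagonalize the Dehn twist formally, and extract from it the difference operators in $x$ and in $\la$. Until Section~\ref{subsec-spec} we take $b$ to be generic.

\subsection{The Harish-Chandra series}
Let $\mathbb A$ be the algebra of formal sums $\sum_\nu X^\nu a_\nu(Z)$, where the $a_\nu$ are rational and $\nu\in P$ runs over finitely many translates of $-Q_+$. Conjugation by $D_0$ gives its automorphism
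$$
\tau\big(X^\nu a(Z)\big)=q^{(\nu,\nu)}X^\nu Z^{-\nu}a(Z),
$$
which fixes only the functions of $Z$. We put
$$
E=E_1\cdots E_r,\qquad E_j=\sum_{n\ge0}\frac{q_j^{n^2}Y_j^n}{(q_j^2;q_j^2)_n},\qquad E_j^{-1}=\sum_{n\ge0}\frac{(-q_j)^nY_j^n}{(q_j^2;q_j^2)_n}.
$$
By~\eqref{func}, the operators $EZ^\mu E^{-1}$ and $\Phi Z^\mu\Phi^{-1}$ coincide. Both are equal to $Z^\mu$ times a rational function of $Y$.

\begin{defn}
Let $\Js=\sum_{\beta\in Q_+}Y^\beta J_\beta(Z)$ be the solution of $E\Js=\tau(\Js)$ with $J_0=1$. We write $J(\la,x)=\sum_\beta J_\beta(z)Y^\beta$.
\end{defn}

If $E^{-1}=\sum\varepsilon_\beta Y^\beta$, the defining equation is the fermionic recursion of \cite{FFJMM09}:
\beq
\label{recursion}
\big(1-q^{(\beta,\beta)}z^\beta\big)J_\beta=\sum_{0\le\beta'<\beta}\varepsilon_{\beta-\beta'}\,q^{(\beta',\beta')}z^{\beta'}J_{\beta'}.
\eeq
Let $\dagger$ be the antilinear anti-automorphism of $\mathbb A$ fixing all $X^\nu$ and $Z^\mu$. It commutes with $\tau$ and inverts $E$. Hence $\Js^\dagger\Js$ is fixed by $\tau$, and so $\Js^\dagger=\Js^{-1}$.

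For $\theta\in V$, let $\deg_\theta$ be the degree on rational functions with $\deg_\theta z^\mu=(\theta,\mu)$. Induction in~\eqref{recursion} gives
\beq
\label{degree}
\deg_\theta J_\beta\le-\max\big((\theta,\beta),0\big),
\eeq
and the same bound holds for the coefficients of $\Js^{-1}=\Js^\dagger$.

The assignment $\iota(X^\nu a(Z))=a(z)T_\nu$ is an anti-homomorphism. It satisfies $Ae_\la=\iota(A)e_\la$ and $\iota(\tau A)=\gamma^{-1}\iota(A)\gamma$.

\begin{example}
Let $\Js_j$ be the series obtained by using $E_j$ in place of $E$. Put $\alpha=\alpha_j$ and $\omega=\alpha/2$, enlarging $P$ for the duration of this example. The operator $H=Z^\omega+(1+q_j^{-1}Y_j)Z^{-\omega}$ satisfies $E_jHE_j^{-1}=\tau(H)$. Therefore $H\Js_j=\Js_j(Z^\omega+Z^{-\omega})$, and the coefficient of $Y_j^n$ in $\Js_j$ is
$$
\frac{(-q_j)^n}{(q_j^2;q_j^2)_n\,(q_j^2z^\alpha;q_j^2)_n}.
$$
Comparing coefficients, we get $\Js_j^{-1}X^\omega\Js_j=X^\omega+X^{-\omega}q_jZ^\alpha(1-Z^\alpha)^{-1}(1-q_j^2Z^\alpha)^{-1}$. By~\eqref{c-shift},
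\beq
\label{M-rank1}
\cb_j\,\iota(\Js_j^{-1}X^\omega\Js_j)\,\cb_j^{-1}=iq_j^{1/2}\left(\frac1{1-z^\alpha}T_\omega+\frac1{1-z^{-\alpha}}T_{-\omega}\right).
\eeq
\end{example}

\subsection{The dual Toda operators}
\begin{defn}
For $\mu\in P_+$ we set
$$
M_\mu=\cb\cdot\iota(\Js^{-1}X^\mu\Js)\cdot\cb^{-1}=\sum_{\nu\in\mu-Q_+}M_{\mu\nu}(z)T_\nu .
$$
\end{defn}

By construction, $M_{\mu\mu}=\cb/T_\mu\cb$, and $M_\mu$ acts on the formal series $\cb(\la)e_\la(x)J(\la,x)$ as multiplication by $X^\mu$. Since $\Js^\dagger=\Js^{-1}$ and $m$ is proportional to $|\cb|^{-2}$, the operator $M_\mu$ is formally self-adjoint with respect to $m(\la)d\la$.

\begin{prop}
\label{prop-M}
The operator $M_\mu$ commutes with $W$, and $M_{\mu\nu}=0$ unless $\nu\in N(\mu)$. Its coefficients have poles only on root divisors, and it preserves $\C[P]^W$.
\end{prop}

\begin{proof}
Fix $j$. Let $\mathcal B\subset\mathbb A$ be the subalgebra generated by two families of elements. The first consists of all $\tau^n(\Js_j^{-1}X^\nu\Js_j)$ with $n\in\Z$ and $(\nu,\alpha_j)\ge0$. The second consists of the $s_j$-invariant rational functions of $Z$ with no poles along the divisors $z^{\alpha_j}=\const$. The algebra $\mathcal B$ is $\tau$-stable. For $A\in\mathcal B$, the operator $\cb_j\iota(A)\cb_j^{-1}$ is a finite sum with these properties:
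\begin{itemize}
\item[(a)] it commutes with $s_j$;
\item[(b)] its coefficients can have a pole along $z^{\alpha_j}=\const$ only if the constant lies in $q_j^{2\Z}$;
\item[(c)] it preserves the space of $s_j$-invariant meromorphic functions on $V_\C$ that have no poles along the hyperplanes $t_j\in ib_j\Z$.
\end{itemize}
It suffices to check this on generators. The second family is clear. A member of the first gives a power of~\eqref{M-rank1}, times a shift orthogonal to $\alpha_j$, conjugated by a power of $\gamma$. The only pole of~\eqref{M-rank1} relevant to (c) is the simple one at $t_j=0$, and it cancels by symmetry.

We grade $\mathbb A$ by the class of $\nu$ modulo $\alpha_j$. We claim that if $A\in\mathcal B$ is homogeneous of nonzero degree, then $(\tau-1)^{-1}A\in\mathcal B$. Indeed, the support $S$ of $A$ is finite and $s_j$-stable. The polynomial
$$
\chi(y)=\prod_{\nu\in S}\big(y-q^{(\nu,\nu)}Z^{-\nu}\big)
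$$
has coefficients in $\mathcal B$. Letting them act by right multiplication, we have $\chi(\tau)A=0$. No $\nu\in S$ is proportional to $\alpha_j$, so $\chi(1)$ is invertible in $\mathcal B$, and the claim follows.

Now write $\Js=\Js_j\Js'$. Then $\tau(\Js')=G\Js'$, where $G=\Js_j^{-1}(E/E_j)\Js_j$. Since $(-\alpha_k,\alpha_j)\ge0$ for $k\ne j$, all homogeneous components of $G$ lie in $\mathcal B$, and the one of degree zero is $1$. The degree zero component of $\Js'$ is fixed by $\tau$, so it is $1$ as well. By the claim and induction, all components of $\Js'$ lie in $\mathcal B$. The same is then true of
$$
\Js^{-1}X^\mu\Js=(\Js')^{-1}(\Js_j^{-1}X^\mu\Js_j)\Js'.
$$
The function $\cb/\cb_j$ is $s_j$-invariant, and has neither zeros nor poles along hyperplanes $t_j=\const$. Thus all components of $M_\mu$ satisfy (a)--(c).

As $j$ was arbitrary, $M_\mu$ commutes with $W$. Its support is a $W$-stable subset of $\mu-Q_+$, and so lies in $N(\mu)$. By~\eqref{recursion}, on each polar divisor of its coefficients some $z^\beta$ with $0\ne\beta\in Q_+$ is constant. By invariance, $W\beta\subset\pm Q_+$. This forces $\beta$ to be proportional to a root. Otherwise $\beta$ would be orthogonal to a regular vector, and moving that vector into $C$ would give a contradiction. So each polar divisor is $W$-conjugate to one covered by (b), and is a root divisor.

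Finally, let $h$ be an orbit sum. Then $M_\mu h$ is $W$-invariant, and is a monomial times a rational function of $z^{\alpha_1},\dots,z^{\alpha_r}$. If it had a pole, it would have one along the whole of some set $\{z^{\alpha_j}=q_j^{2k}\}$. This set contains the hyperplane $t_j=ikb_j$, contrary to (c).
\end{proof}

\begin{lemma}
\label{J-poles}
The poles of $J_\beta$ are simple, and lie on the sets $\{q_\alpha^{2k}z^\alpha=1\}$ with $\alpha>0$, $k\ge1$ and $k\alpha\le\beta$.
\end{lemma}

\begin{proof}
Take $\mu\in P_+$ regular. By Proposition~\ref{prop-M}, the coefficients $a_\nu$ of $\Js^{-1}X^\mu\Js$ have poles only on root divisors. We have
$$
J_\beta-T_\mu J_\beta=\sum_{0<\beta'\le\beta}a_{\mu-\beta'}\,T_{\mu-\beta'}J_{\beta-\beta'},
$$
and by induction the right hand side has poles only on root divisors. If $J_\beta$ had any other polar divisor, all its translates by powers of $T_\mu$ would be polar too. They are distinct, since some $z^{\beta''}$ with $0\ne\beta''\in Q_+$ is constant on the divisor. This is impossible.

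On a component of $\{q_\alpha^{2k}z^\alpha=1\}$ with $\alpha>0$, the factor $1-q^{(\beta,\beta)}z^\beta$ with $0\ne\beta\in Q_+$ vanishes identically only for $\beta=k\alpha$, and then to first order. The Lemma now follows from~\eqref{recursion}.
\end{proof}

\subsection{The Toda Hamiltonians}
\begin{defn}
For $h\in\C[P]^W$ we set $H_h=\Js\,h(Z)\,\Js^{-1}$. The \emph{Toda Hamiltonians} are the operators $H_j=H_{h_j}$.
\end{defn}

These operators commute with each other, and satisfy $H_j^\dagger=H_j$ and
\beq
\label{H-comm}
EH_hE^{-1}=\tau(H_h).
\eeq
Equation~\eqref{H-comm} and the constant term $h(Z)$ determine $H_h$. For this reason, in type $A$ we recover the Hamiltonians of \cite{SS18}.

\begin{prop}
\label{prop-H}
We have $H_j=\sum_{\nu\in N(\omega_j)}H_{j\nu}(Y)Z^\nu$, where the $H_{j\nu}$ are polynomials. For $\nu\in W\omega_j$, the polynomial $H_{j\nu}$ is a product of factors of the form $1+q^kY_l$.
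\end{prop}

\begin{proof}
Write $H_j=\sum Y^\beta g_\beta(Z)$, and suppose that $g_{\beta'}$ is a Laurent polynomial for all $\beta'<\beta$. By~\eqref{H-comm}, so is $(1-q^{(\beta,\beta)}z^\beta)g_\beta$. On the other hand, $H_j\Js=\Js h_j(Z)$ gives
$$
g_\beta=(h_j-T_{-\beta}h_j)J_\beta-\sum_{0<\beta'<\beta}(T_{-\beta'}g_{\beta-\beta'})J_{\beta'}.
$$
By Lemma~\ref{J-poles}, a pole of $g_\beta$ can thus occur only if $\beta=k\alpha$, and only along $q_\alpha^{2k}z^\alpha=1$. There the $J_{\beta'}$ are regular, $J_\beta$ has at most a simple pole, and $T_{-\beta}h_j=s_\alpha h_j=h_j$. So $g_\beta$ is a Laurent polynomial.

By~\eqref{degree} we have $\deg_\theta g_\beta\le\deg_\theta h_j-\max((\theta,\beta),0)$ for all $\theta$. This confines the exponents of $g_\beta$ to $N(\omega_j)$. Using both $\theta$ and $-\theta$, we also see that $g_\beta=0$ for all but finitely many $\beta$.

Let $\nu=w\omega_j$, and choose $\theta\in wC$ orthogonal to no nonzero element of $Q$. Let $J^-$ and $J^+$ be the parts of $\deg_\theta$-degree zero in $\Js$ and $\tau(\Js)$. They are power series in $Y$ with constant term $1$, and $EJ^-=J^+$. By~\eqref{degree}, the other terms of $J^\pm$ have $\pm(\theta,\beta)>0$. Factor $E=E^-E^+$ according to the sign of $(\theta,\alpha_l)$. Then $E^-J^-=(E^+)^{-1}J^+$, and both sides must equal $1$. Hence $H_{j\nu}Z^\nu=(E^-)^{-1}Z^\nu E^-$. Since $(\theta,\alpha_l)<0$ implies $(\nu,\alpha_l)\le0$, this has the stated form.
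\end{proof}

\subsection{Specialization}
\label{subsec-spec}
If we expand the $J_\beta$ in powers of $z^{-\alpha_1},\dots,z^{-\alpha_r}$, we obtain $\Js=\tau^{-1}(E)\tau^{-2}(E)\cdots$. Conjugation by each factor, or by its inverse, takes a monomial to a series whose coefficients are integer Laurent polynomials in a fixed fractional power of $q$. Therefore the coefficients of $H_j$ are Laurent polynomials in that power of $q$. The same holds for the coefficients of $M_\mu$ after multiplication by finitely many factors $1-z_s$.

As $q$ was transcendental, we may now specialize these expressions. This defines $H_j$ and $M_\mu$ for every $b>0$, and defines $H_j$ for complex $b$ as well. Proposition~\ref{prop-H}, the equality $H_j^\dagger=H_j$ for real $b$, and the identity
\beq
\label{Phi-H}
\Phi H_j\Phi^{-1}=\tau(H_j)
\eeq
of difference operators all remain valid.

\section{The wave operator}
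\label{sect-wave}

In this section $b>0$ is arbitrary. We construct the isometry that will become the inverse Whittaker transform, and prove a regularity lemma for weak solutions of difference equations.

\subsection{Existence and intertwining relations}
\begin{prop}
\label{cook}
For $\phi\in L^2(C)$, the limit
$$
\Omega\phi=\lim_{n\to+\infty}D^{-n}D_0^n\phi^\vee
$$
exists and depends continuously on $b$. The operator $\Omega\colon L^2(C)\to L^2(V)$ is an isometry, and $D\Omega=\Omega\gamma$.
\end{prop}

\begin{proof}
We use Cook's method \cite[Section XI.3]{RS79}. It is enough to take $\phi\in C_c^\infty(C)$. Let $\Xi\subset C$ be a compact neighbourhood of its support. Integration by parts gives
\beq
\label{nonstat}
|D_0^n\phi^\vee(x)|\le K_N(n+|x|)^{-N}\qquad\text{for } x\notin n\Xi\text{ and all } N.
\eeq
On $n\Xi$ we have $|\Phi-1|\le Ke^{-\ep n}$. Consecutive terms of our sequence differ in norm by $\|(\Phi-1)D_0^n\phi^\vee\|$, and this is summable locally uniformly in $b$. The assertions follow.
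\end{proof}

The twist does not preserve $\Fc$, because $\Phi^{\pm1}$ have poles. So the passage from~\eqref{Phi-H} to a statement about operators needs an argument.

\begin{lemma}
\label{commute}
For $f,g\in\Fc$ and $n\ge0$, we have $\ha{D^nH_jf,g}=\ha{D^nf,H_jg}$.
\end{lemma}

\begin{proof}
We have $D_0\Fc_{2\rho}\subset\Fc_\rho$. For $|\eta|<\ep/b$, the functions $\Phi^{\pm1}(x+i\eta)$ are holomorphic and bounded by $K_be^{K|x||\eta|}$, where $\ep$ and $K$ depend only on $R$. Hence $D\Fc_{K\rho}\subset\Fc_\rho$ for $\rho<\ep/b$, again with $K$ independent of $b$. For fixed $n$ and small $b$, it follows that $D^k\Fc\subset\Fc_1$ for all $k\le n$. The exponents occurring in $H_j$ and $\tau(H_j)$ are $O(b)$. So for small $b$, the identities $D_0H_j=\tau(H_j)D_0$ and~\eqref{Phi-H} may be applied at each of the $n$ steps, and $H_j$ may be moved across the scalar product. This proves the Lemma for small $b$.

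Now write the right hand side as $\int(D^nf)(H_j^t\bar g)$, where $H_j^t$ is the formal transpose. Both sides are then holomorphic in $b$ near $\R_{>0}$, so they agree for all $b>0$.
\end{proof}

\begin{prop}
\label{intertwine}
For $f\in\Fc$, we have $\Omega^*H_jf=h_j\Omega^*f$.
\end{prop}

\begin{proof}
Take $\phi$ and $\Xi$ as above, and put $g_n=e^{-(p,p)}\mathbf 1_{n\Xi}D_0^n\phi^\vee\in\Fc$. The operator $Z^\nu e^{-(p,p)}$ is convolution with a Gaussian. Hence $Y^\beta Z^\nu e^{-(p,p)}\mathbf 1_{n\Xi}$ has norm $O(e^{-\ep n})$ for $0\ne\beta\in Q_+$, and so $(H_j-h_j(Z))g_n\to0$. Put $\phi_1=e^{-(\la,\la)}\phi$. By~\eqref{nonstat}, we have $D^{-n}g_n\to\Omega\phi_1$ and $D^{-n}h_j(Z)g_n\to\Omega(h_j\phi_1)$. Lemma~\ref{commute} now gives
$$
\ha{H_jf,\Omega\phi_1}=\lim\ha{D^nH_jf,g_n}=\lim\ha{D^nf,H_jg_n}=\ha{f,\Omega(h_j\phi_1)}.\qedhere
$$
\end{proof}

\subsection{Regularity of weak solutions}
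The next lemma will be applied both in $x$ and in $\la$, so we call the variable $y$. By an \emph{exponential polynomial} we mean a finite linear combination of the functions $e^{2\pi(\eta,y)}$ with $\eta\in V$. A function $u$ with $e^{-K|y|}u\in L^2(V)$ defines a functional on $\Fc$. The shifts $T_\nu$ and exponential polynomials act on such functionals by transposition, and equations understood in this way are called \emph{weak}.

\begin{lemma}
\label{regularity}
Let $a_j$ and $a_{j\nu}$ be exponential polynomials, with $a_{j\nu}\ne0$ for $\nu\in W\omega_j$. Let $u_n$, $n\in\Z_{\ge0}^r$, be functions with $e^{-K|y|}u_n\in L^2(V)$ that satisfy the weak equations
$$
\sum_{\nu\in N(\omega_j)}a_{j\nu}T_\nu u_n=a_ju_{n+1_j},\qquad j=1,\dots,r,
$$
where $1_j$ is the $j$-th unit vector. Then for every $L$ there is a product $\varrho$ of translates $T_\mu a_{j\nu}$, with $\mu\in P$ and $\nu\in W\omega_j$, such that $\varrho u_0$ is holomorphic for $|\Im y|<L$, and there
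$$
|\varrho u_0(y)|\le K'e^{K'|\Re y|}\max_{|n|\le K'}\|e^{-K|y|}u_n\|.
$$
The constant $K'$ and the list of factors of $\varrho$ do not depend on the $u_n$. They can be chosen uniformly when $b$ ranges over a compact interval, and the $a_j$, $a_{j\nu}$ have boundedly many terms with bounded exponents and coefficients.
\end{lemma}

\begin{proof}
For $y_0,\xi\in V$, let $\mathcal Gu(y_0,\xi)$ be the value of $u$ on $e^{-\pi(y-y_0,y-y_0)-2\pi i(\xi,y)}$. Completing squares gives
\begin{align*}
|\mathcal G(T_\nu u)(y_0,\xi)|&=e^{2\pi b(\nu,\xi)+\pi b^2(\nu,\nu)}\,|\mathcal Gu(y_0,\xi+b\nu)|,\\
\mathcal G(e^{2\pi(\eta,y)}u)(y_0,\xi)&=e^{2\pi(\eta,y_0)+\pi(\eta,\eta)}\,\mathcal Gu(y_0+\eta,\xi).
\end{align*}
Say that $\varrho$ has order $\sigma$ if, for all $n$, we have $|\mathcal G(\varrho u_n)|\le K'e^{K'|y_0|+2\pi\sigma|\xi|}$ times the maximum of the weighted norms of the $u_{n'}$ with $|n'-n|\le K'$. The function $\varrho=1$ has order $0$.

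Suppose that $\varrho$ has order $\sigma$. Let $\varrho'$ be the product of the $T_\nu\varrho$ over $\nu\in\{0\}\cup\bigcup_jN(\omega_j)$. Given $\xi$, choose $j$ and $\nu_0$ by Lemma~\ref{vertex}, and multiply the $j$-th equation by $\varrho'$. The term with $\nu=\nu_0$ becomes $T_{\nu_0}(\varrho_{\nu_0}u_n)$, where $\varrho_{\nu_0}=T_{-\nu_0}(\varrho'a_{j\nu_0})$. Each of the other terms is an exponential polynomial times $T_\nu(\varrho u_n)$ or $\varrho u_{n+1_j}$. Applying $\mathcal G$ at $(y_0,\xi-b\nu_0)$, we find that $\mathcal G(\varrho_{\nu_0}u_n)$ obeys the bound of order $\sigma-b\delta$ at this $\xi$. Multiplication by exponential polynomials does not change $\xi$. Hence the product of the $\varrho_{\nu_0}$ over all $\nu_0$ has order $\sigma-b\delta$.

After finitely many steps we reach order $-L-1$, and Fourier inversion in $\xi$ completes the proof. All constants are uniform as stated.
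\end{proof}

\begin{cor}
\label{cor-reg}
Suppose that $e^{-K|x|}u_n\in L^2(V)$ and $H_ju_n=u_{n+1_j}$ weakly. Then $u_0$ extends to a meromorphic function on $V_\C$, which is holomorphic on $C+iV$ and near $V$. A weak equation $H_ju=u'$ or $\tilde H_ju=u'$ between two such functions holds pointwise.
\end{cor}

\begin{proof}
By Proposition~\ref{prop-H}, the factor $\varrho$ vanishes only on hyperplanes $(\alpha_j,x)=\const\in i\R$. A pole along $(\alpha_j,x)=0$ is excluded by square integrability. For the last claim, multiply the equation by the relevant translates of $\varrho$. All terms then become holomorphic and exponentially bounded in a wide tube, so the contours can be shifted.
\end{proof}

\section{The $b$\,-Whittaker functions}
\label{sect-whit}

Throughout this section $b$ is generic. We first define the $b$\,-Whittaker function by a series, valid far inside the dominant chamber. We then identify it with the kernel of the wave operator, which extends it to all $x$.

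\subsection{Convergence of the series}
\begin{lemma}
\label{J-bound}
If $\beta$ has height $n\ge1$, then
$$
|J_\beta(z)|\le K^n\prod_{\alpha>0}\max_{1\le k\le n}\frac{1+|z^\alpha|}{|1-q_\alpha^{2k}z^\alpha|}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{J-poles}, the function $N_\beta=J_\beta\prod_{\alpha>0}\prod_{k=1}^n(1-q_\alpha^{2k}z^\alpha)$ is a Laurent polynomial. By~\eqref{degree}, its Newton polytope lies in that of the double product. On the compact torus where all $|z^{\alpha_j}|=1/2$, the recursion~\eqref{recursion} and the bound~\eqref{generic} give $|J_\beta|\le K^n$. So the coefficients of $N_\beta$ are at most $K^n$, and $|N_\beta|\le K^n\prod_\alpha(1+|z^\alpha|)^n$ everywhere. Finally, if $k_0$ minimizes $|1-q_\alpha^{2k}z^\alpha|$, then
$$
|1-q_\alpha^{2k}z^\alpha|\ge\tfrac16(1+|z^\alpha|)\,|1-q_\alpha^{2(k-k_0)}|.
$$
We multiply these inequalities over $k\ne k_0$ and apply~\eqref{generic} again.
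\end{proof}

Fix $U=\{x\in V\mid(\alpha_j,x)>K_0\text{ for all }j\}$ with $K_0$ large. For $x\in U+iV$ and regular $\Re\la$, we may then define
$$
\psi_\la(x)=e_\la(x)J(\la,x)\tilde J(\la,x),\qquad \Sigma_\la(x)=\sum_{w\in W}\cb(w\la)\psi_{w\la}(x).
$$
The series $\tilde J$ is invariant under shifts of $x$ or $\la$ by $ibP$. Thus $H_h\psi_\la=h(z)\psi_\la$. Since $M_\mu$ commutes with $W$, we get
\beq
\label{Sigma-eq}
H_h\Sigma_\la=h(z)\Sigma_\la,\qquad X^\mu\Sigma_\la=M_\mu\Sigma_\la .
\eeq

The poles of the individual terms of $\Sigma$ are dense in the real hypersurfaces $\Re(\alpha,\la)=0$. We now show that they all cancel.

\begin{prop}
\label{entire}
The function $\Sigma$ extends holomorphically to $V_\C\times(U+iV)$. For $x$ in a compact set and $\Im\la$ bounded, we have $|\Sigma_\la(x)|\le Ke^{K|\Re\la|}$.
\end{prop}

\begin{proof}
The poles of $\cb J_\beta\tilde J_{\tilde\beta}$ lie on hyperplanes $t_\alpha=ikb_\alpha+ilb_\alpha^{-1}$, and they are simple. Indeed, $J_\beta$ can be singular only for $k\le-1$, and $\tilde J_{\tilde\beta}$ only for $l\le-1$. The factor $\cb$ has a pole when $k,l\ge0$ and a zero when $k,l\le-1$.

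Fix $j$, and consider the tube $\mathcal R_j$ defined by $\Re(\alpha,\la)>0$ for all positive $\alpha\ne\alpha_j$. We use $t=t_j(\la)$ and $\la^\perp$ as coordinates. In $\mathcal R_j$, all poles have the form $t=\sigma$ with $\sigma\in ib_j\Z+ib_j^{-1}\Z$. On a compact subset, a term of $\Sigma$ in which $\beta$ and $\tilde\beta$ have total height $n$ has $O(n)$ poles. By~\eqref{generic}, their mutual distances are at least a constant times $K^{-n}$. By Lemma~\ref{J-bound}, the term is at most a constant times
$$
K^n|Y^\beta\tilde Y^{\tilde\beta}|\Big(1+\sum_\sigma|t-\sigma|^{-1}\Big),
$$
where $\sigma$ runs over its poles and $K$ does not depend on the compact subset. For $K_0$ large, the series therefore converges in $L^1_{\mathrm{loc}}$. Its sum is holomorphic in $\la^\perp$ and $x$, and
$$
\frac{\partial\Sigma}{\partial\bar t}=\sum_\sigma r_\sigma(\la^\perp,x)\,\delta(t-\sigma),
$$
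where the $r_\sigma$ are holomorphic and $\sum|r_\sigma|$ converges locally uniformly.

Let $S$ be the set of those $\sigma$ for which $r_\sigma=0$. As $\Sigma$ is even in $t$, we have $S=-S$ and $0\in S$. Put $\mu=\omega_j$. For $h\in\C[P]^W$, equations~\eqref{Sigma-eq} give
$$
\prod_{\nu\in N(\mu)\setminus\mu}\big(H_h-(T_\nu h)(z)\big)\,X^\mu\Sigma=g\,T_\mu\Sigma,\qquad g=M_{\mu\mu}\prod_{\nu\in N(\mu)\setminus\mu}(T_\mu h-T_\nu h).
$$
We claim that at a general point of any hyperplane $t=\sigma$, the function $g$ is holomorphic and nonzero for a suitable $h$. The only weight in $N(\mu)\setminus\mu$ on the line $\mu+\Z\alpha_j$ is $s_j\mu$. So by~\eqref{c-shift} and Lemma~\ref{stab}, the claim is clear unless $z^{\alpha_j}=1$. In that case $M_{\mu\mu}$ has a simple pole, and the only factor forced to vanish is
$$
T_\mu h-T_{s_j\mu}h=T_\mu h-s_j(T_\mu h).
$$
For suitable $h$ it vanishes to exactly first order, because the image of $\la-ib\mu$ in the torus has trivial stabilizer in $W$. This proves the claim.

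Applying $\partial/\partial\bar t$ near such a point, we see that $\sigma\in S$ implies $\sigma-ib_j\in S$. Dually, it implies $\sigma-ib_j^{-1}\in S$. Hence all $r_\sigma$ vanish, and $\Sigma$ is holomorphic on $\mathcal R_j$.

By $W$-invariance, $\Sigma$ is holomorphic wherever $\Re\la$ lies on at most one wall. The set of such real parts is connected and its convex hull is $V$. By Bochner's theorem \cite[Theorem 2.5.10]{Hor90}, a function holomorphic on a tube with connected base extends to the convex hull of the tube. So $\Sigma$ is entire in $\la$.

For the bound, let $\ep=1/(3|R_+|)$. A term of height $n$ is at most $K^n|Y^\beta\tilde Y^{\tilde\beta}|e^{K|\Re\la|}$ times $3|R_+|$ factors, each with integral $O(n+1)$ over any unit ball in the given range of $\Im\la$. By H\"older's inequality and the subadditivity of $y\mapsto y^\ep$, the integral of $|\Sigma|^\ep$ over the unit ball centred at $\la$ is at most $Ke^{K|\Re\la|}$. It remains to note that $|\Sigma|^\ep$ is plurisubharmonic.
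\end{proof}

\subsection{Solutions of the Toda equations}
\begin{prop}
\label{basis}
Let $\la\in C$. Suppose that $u$ is holomorphic on $U+iV$, and that $H_ju=h_j(z)u$ and $\tilde H_ju=\tilde h_j(\tilde z)u$ for all $j$. Then $u$ is a linear combination of the functions $\psi_{w\la}$, $w\in W$.
\end{prop}

\begin{proof}
By analytic continuation, we are free to move $\Re x$ further into $C$. The ideal of $\C[P]$ generated by the $h_j(Z)-h_j(z)$ is the ideal of the free orbit $Wz$. Choose a set $B_0$ of $|W|$ weights whose monomials form a basis of the quotient. Fix $x$, and put $v(\mu)=Z^\mu u(x)$ for $\mu\in P$.

For large $|\mu|$, choose $j$ and $\nu_0$ by Lemma~\ref{vertex} with $\xi=\mu$. The equation $Z^{\mu-\nu_0}(H_j-h_j(z))u=0$ expresses $v(\mu)$ through values $v(\mu')$ with $|\mu'|<|\mu|$. By Proposition~\ref{prop-H}, the coefficients are bounded for small $Y$. So $v$ is determined by its restriction to a finite set $B\supset B_0$. Since $H_j=h_j(Z)+O(Y)$, the vanishing of $v$ on $B_0$ implies $\max_B|v|\le K|Y|\max_B|v|$. For small $Y$, it therefore implies $v=0$.

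For small $Y$, the $|W|$ solutions $e_{w\la}J(w\la,\cdot)$ have independent restrictions to $B_0$. It follows that
$$
u=\sum_wf_w\,J(w\la,\cdot),\qquad Z^\mu f_w=e^{2\pi b(\mu,w\la)}f_w,
$$
with uniquely determined holomorphic $f_w$. The operators $\tilde H_j$ commute with all $Z^\mu$ and $Y^\beta$. By uniqueness, each $f_w$ solves the dual equations. The dual argument gives $f_w=\sum_{w'}f_{ww'}\tilde J(w'\la,\cdot)$, where, by uniqueness once more,
$$
Z^\mu f_{ww'}=e^{2\pi b(\mu,w\la)}f_{ww'},\qquad \tilde Z^{\tilde\mu}f_{ww'}=e^{2\pi b^{-1}(\tilde\mu,w'\la)}f_{ww'}.
$$
The function $f_{ww'}/e_{w\la}$ is $ibP$-periodic, and hence bounded on each plane $x+iV$. If $w\ne w'$, some dual shift multiplies it by a number larger than $1$, so it vanishes. If $w=w'$, it is invariant under a dense subgroup of $iV$, so it is constant.
\end{proof}

\subsection{The kernel of the wave operator}
Let $\phi\in L^2(C)$ have compact support. By Proposition~\ref{intertwine}, the functions $u_n=\Omega(h_1^{n_1}\cdots h_r^{n_r}\phi)$ satisfy the hypotheses of Corollary~\ref{cor-reg}. By Lemma~\ref{regularity}, evaluation of $\Omega\phi$ at $x\in C+iV$ is bounded in terms of $\|\phi\|$, locally uniformly in $x$, when the support of $\phi$ is fixed. Thus
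$$
\Omega\phi(x)=\int_C\phi(\la)\psi^+_\la(x)\,d\la
$$
for a kernel which, for almost every $\la$, is holomorphic in $x\in C+iV$ and solves both sets of Toda equations.

\begin{prop}
\label{kernel}
For almost every $\la\in C$, we have $\cb(\la)\psi^+_\la=\Sigma_\la$ on $U+iV$.
\end{prop}

\begin{proof}
By Proposition~\ref{basis}, we have $\psi_\la^+=\sum_wC_w(\la)\psi_{w\la}$ with measurable coefficients. Put $e(x)=\sum_je^{-\ep(\alpha_j,x)}$. For $x\in U$ and almost every $\la$,
$$
\Big|\psi_\la^+(x)-\sum_wC_w(\la)e_{w\la}(x)\Big|\le K(\la)e(x).
$$
Call a sequence $u_n\in L^2(V)$ \emph{receding} if there are functions $u_n'$, compactly supported in $U$, with $\|u_n-u_n'\|\to0$ and $\int|u_n'|e\to0$. For such a sequence,
\beq
\label{far}
\Omega^*u_n(\la)-\sum_w\overline{C_w(\la)}\,\hat u_n(w\la)\longrightarrow0
\eeq
in measure on compact subsets of $C$.

First take $u_n=D_0^n\phi^\vee$ with $\phi\in C_c^\infty(C)$. This sequence is receding by~\eqref{nonstat}, and $\Omega^*u_n-\gamma^n\phi\to0$ by the definition of $\Omega$. Hence $C_1=1$.

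Next fix $j$ and $w$ such that $t_j>0$ on $wC$, and let $\phi\in C_c^\infty(wC)$. Put
$$
g=\int\phi(\la)\Psi^j_\la\,d\la,\qquad v_n^+=D_0^n(\cb_j\phi)^\vee,\qquad v_n^-=D_0^{-n}(\cb_j\cdot s_j\phi)^\vee .
$$
We have $\|D_j^{\pm n}g-v_n^\pm\|\to0$ as $n\to+\infty$. To see this, insert~\eqref{rank1} into $D_j^{\pm n}g=\int\gamma^{\pm n}\phi\,\Psi_\la^j\,d\la$. The main terms are handled as in~\eqref{nonstat}. The remainder tends to zero by the Plancherel formula in $\la^\perp$, the Riemann--Lebesgue lemma in $t_j(\la)$, and dominated convergence. Consequently $\|D_j^{2n}v_n^--v_n^+\|\to0$.

Now let $y\perp\alpha_j$ tend to infinity in such a way that $(\alpha_k,y)\to+\infty$ for all $k\ne j$. The conjugate of $D$ by translation through $y$ tends strongly to $D_j$. If we choose $y_n$ growing fast enough, the translates $u_n^\pm(x)=v_n^\pm(x-y_n)$ are therefore receding and satisfy $\|D^{2n}u_n^--u_n^+\|\to0$. Thus $\gamma^{2n}\Omega^*u_n^--\Omega^*u_n^+\to0$. Substituting~\eqref{far} and cancelling a common factor of modulus $|\phi(w\la)|$, we obtain
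$$
\overline{C_{s_jw}(\la)}\,\cb_j(s_jw\la)=\overline{C_w(\la)}\,\cb_j(w\la).
$$
The two values of $\cb_j$ have equal modulus, and $\cb/\cb_j$ is $s_j$-invariant. So $C_{s_jw}\,\cb(w\la)=C_w\,\cb(s_jw\la)$. Induction on the length of $w$ gives $C_w=\cb(w\la)/\cb(\la)$.
\end{proof}

\subsection{Analytic properties of the $b$\,-Whittaker functions}
It is convenient to work with the complex conjugate of the transform. For $f\in L^2(V)$, let $\Vc f$ be the $W$-invariant function that equals $\cb\cdot\overline{\Omega^*\bar f}$ on $C$. By~\eqref{c-shift}, its norm in $L^2(V,m)$ is $\|\Omega^*\bar f\|\le\|f\|$. If $f$ is compactly supported in $U$, then $\Vc f(\la)=\int f\Sigma_\la$ by Proposition~\ref{kernel}.

\begin{prop}
\label{prop-Psi}
There is an entire, $W$-invariant family of functions $\Psi_\la$ on $V$, extending $\Sigma_\la|_U$, such that $\Vc f(\la)=\int f\Psi_\la$ for $f\in\Fc$. It satisfies the weak equations $H_j\Psi_\la=h_j(z)\Psi_\la$, and $M_\mu\Psi_\la=X^\mu\Psi_\la$. For every $L$ we have
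\beq
\label{estimate}
\|e^{-K|x|}\Psi_\la\|\le Ke^{K|\Re\la|}\qquad\text{when}\qquad|\Im\la|\le L,
\eeq
where $K$ is uniform over generic $b$ in a compact interval.
\end{prop}

\begin{proof}
For $g\in\Fc$, put $\Vc^tg=\Omega\big(\cb\,m\sum_{w}wg\big)$. Then $\int g\,\Vc f\,m\,d\la=\int f\,\Vc^tg\,dx$. The function $\Vc^tg$ is real-analytic on $V$ by Corollary~\ref{cor-reg}, and on $U$ it equals $\int_V g\,\Sigma_\la\,m\,d\la$.

Let $\mu=\omega_j$. Choose a product $a_j$ of factors $1-z_s$ such that all $a_{j\nu}=a_jM_{\mu\nu}\,m/T_\nu m$ are Laurent polynomials. By~\eqref{Sigma-eq}, we have $a_jX^\mu m\Sigma=\sum_\nu a_{j\nu}T_\nu(m\Sigma)$. We integrate this against $g$ and shift contours, which Proposition~\ref{entire} permits. The result is
$$
X^\mu\,\Vc^t(a_jg)=\Vc^t\Big(\sum_\nu T_{-\nu}(a_{j\nu}g)\Big)
$$
on $U$, and hence on all of $V$ by analyticity.

Now let $f$ decay faster than any exponential in the $L^2$ sense. Pairing the last identity with $f$, we see that the functions $u_n=m\,\Vc(X^{n_1\omega_1+\dots+n_r\omega_r}f)$ satisfy the hypotheses of Lemma~\ref{regularity} in the variable $\la$. By Section~\ref{subsec-spec}, they do so uniformly in $b$. Therefore, on the tube $|\Im\la|<L+1$,
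$$
\varrho\,m\,\Vc f(\la)=\int f\,\Theta_\la,\qquad \|e^{-K|x|}\Theta_\la\|\le Ke^{K|\Re\la|},
$$
for a holomorphic family $\Theta_\la$. The coefficients $a_{j\nu}$ with $\nu\in W\omega_j$ are explicit, by~\eqref{c-shift} and $W$-invariance. They show that $\varrho m$ is an exponential times a product of boundedly many factors $\sinh(\pi b_\alpha^{\pm1}t_\alpha+\const)$, with imaginary constants.

The weak equations $H_j\Theta_\la=h_j(z)\Theta_\la$ hold for real $\la$ by Proposition~\ref{intertwine}, and so they hold throughout the tube. By Corollary~\ref{cor-reg}, a solution is determined by its restriction to $U$, where $\Theta_\la=\varrho m\Sigma_\la$. Thus $\Theta$ vanishes on every hyperplane on which $\varrho m$ does. Dividing by the equation of such a hyperplane gives another holomorphic family of solutions, to which the same reasoning applies. We conclude that $\Psi_\la=\Theta_\la/(\varrho m)$ is holomorphic. As $L$ is arbitrary, it is entire.

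Fix a regular unit vector in $V$. In this complex direction, each $\la$ is the centre of a circle of radius less than $1$ on which all the factors $\sinh$ are uniformly bounded below. The maximum principle then gives~\eqref{estimate}. Finally, $W$-invariance and the equations in $\la$ hold for $x\in U$, and hence for all $x$ by Corollary~\ref{cor-reg}.
\end{proof}

\section{Unitarity of the Whittaker transform}
\label{sect-unit}

In this section we prove Theorem~\ref{main-thm}. The orthogonality relation is the identity $\Omega^*\Omega=1$ of Proposition~\ref{cook}, so the main task is to prove the completeness relation $\Omega\Omega^*=1$. Until Section~\ref{subsec-limit} we take $b$ to be generic.

\subsection{Symmetry of the dual Toda operators}
Unless $\mu$ is small, the coefficients of $M_\mu$ have poles that obstruct the usual contour shift. We get around them by writing $M_\mu$ in terms of the Demazure operators
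$$
\partial_s=(1-z_s)^{-1}(1-s),
$$
where $s$ is a reflection in $\Waff$. The following is a version of a theorem of Kostant and Kumar \cite{KK90}, see also \cite{GKV97}.

\begin{lemma}
\label{KK}
Let $A=\sum_{w\in\Waff}a_w(z)w$ be a finite sum with rational coefficients that preserves $\C[P]$. Then $A$ lies in the algebra generated by $\C[P]$ and the $\partial_s$.
\end{lemma}

\begin{proof}
Take a general point $z_0$ of a divisor $\Gamma$. Laurent polynomials can have arbitrary finite jets at the distinct points $w^{-1}z_0$. By Lemma~\ref{stab}, all $a_w$ are therefore regular along $\Gamma$, unless $\Gamma\subset\{z_s=1\}$. In that case $a_w+a_{sw}$ and $(1-z_s)a_w$ are regular.

Let $w$ have maximal length in the support of $A$. Then $a_w$ has only simple poles, and only for those $s$ with $\ell(sw)<\ell(w)$. The product of Demazure operators along a reduced word for $w$ equals a unit times $\prod_{\ell(sw)<\ell(w)}(1-z_s)^{-1}w$, plus terms of smaller length. We subtract a $\C[P]$-multiple of it from $A$, and continue by induction.
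\end{proof}

\begin{defn}
Let $\Ec$ be the space of entire functions $F$ on $V_\C$ with two properties. First, $F$ decays faster than any exponential in each tube $|\Im\la|\le L$. Second, $F=sF$ on the set $\{z_s=1\}\subset V_\C$, for each reflection $s\in\Waff$.
\end{defn}

The second condition is not empty, since $s$ permutes the infinitely many hyperplanes that make up this set. The space $\Ec$ is stable under $\C[P]$, under $W$, under all $T_\nu$, and under $F\mapsto F^*$, where $F^*(\la)=\overline{F(\bar\la)}$.

It is also stable under $\partial_s$. Indeed, $\partial_sF$ is entire, and it decays by the maximum principle. The condition for $s$ follows from $s\partial_sF=z_s\partial_sF$. For $s'\ne s$, it follows because $1-z_s$ is $s'$-invariant and generically nonzero on $\{z_{s'}=1\}$.

\begin{lemma}
\label{in-E}
For $f\in\Fc$, the function $F=\Vc f$ lies in $\Ec$.
\end{lemma}

\begin{proof}
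We have $h_j^kF=\Vc((H_j^t)^kf)$, so by~\eqref{estimate} each $h_j^kF$ is $O(e^{K|\Re\la|})$ in a given tube, with $K$ independent of $k$. By Lemma~\ref{vertex}, $\max_j|h_j|\ge e^{\ep|\Re\la|}$ for large $|\Re\la|$. This gives the decay.

By $W$-invariance, it suffices to check the second condition for $s\la=s_j\la+ibk\alpha_j$ with $k\ge1$. Put $\mu=k\omega_j$, and take a general point of a hyperplane $t_j=ilb_j^{-1}$, $l\in\Z$. By Lemma~\ref{stab}, we can choose $h\in\C[P]^W$ such that $T_\mu h=T_{s_j\mu}h=1$ at this point, while $T_\nu h$ vanishes there to high order for all other $\nu\in N(\mu)$. The function $M_\mu(hF)=\Vc(X^\mu H_h^tf)$ is entire. By~\eqref{c-shift} and $W$-invariance, the coefficients of $T_\mu$ and $T_{s_j\mu}$ in $M_\mu$ have simple poles at our point, with opposite residues. Hence $T_\mu F=T_{s_j\mu}F$ there.

In other words, for fixed $\la^\perp$ the function $F$ takes the same value at $t_j=ilb_j^{-1}\pm ikb_j$. Since $F$ is even in $t_j$, it takes the same value at $t_j=ikb_j\pm ilb_j^{-1}$. This is the required condition.
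\end{proof}

\begin{prop}
\label{symmetric}
If $F,G\in\Ec$ are $W$-invariant, then
$$
\int_V(M_\mu F)\,\overline G\,m\,d\la=\int_VF\,\overline{M_\mu G}\,m\,d\la .
$$
\end{prop}

\begin{proof}
Let $A\mapsto A'$ denote formal transposition with respect to $\tilde\Delta\,d\la$. We first show that
\beq
\label{parts}
\int_V(AF_1)F_2\,\tilde\Delta\,d\la=\int_VF_1(A'F_2)\,\tilde\Delta\,d\la,\qquad F_1,F_2\in\Ec,
\eeq
for all $A$ in the algebra generated by $\C[P]$, the $T_\nu$ and the $\partial_s$. We have $T_\nu\tilde\Delta=\pm\tilde\Delta$ and $s\tilde\Delta=-\tilde\Delta$. Hence $T_\nu'=\pm T_{-\nu}$ and $\partial_s'=\partial_s+s$. The transposes of the generators thus preserve $\Ec$, and it is enough to check~\eqref{parts} on generators. For $\C[P]$ it is trivial, and for $T_\nu$ it is a contour shift. For $\partial_s$, the function
$$
(\partial_sF_1)F_2-F_1(\partial_s'F_2)=\frac{z_sF_1\cdot sF_2-sF_1\cdot F_2}{1-z_s}
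$$
is entire, rapidly decaying and $s$-invariant. Its integral against $\tilde\Delta$ is unchanged when the contour is moved from $V$ to $sV$, and changes sign under $s$. So it vanishes.

Now take $A=\Delta M_\mu\sum_{w\in W}w$. By Proposition~\ref{prop-M}, the operator $T_{-\mu}A$ satisfies the hypothesis of Lemma~\ref{KK}. We may therefore apply~\eqref{parts} with $F_1=F$ and $F_2=G^*$. We have $\tilde\Delta AF=|W|^2m\,M_\mu F$. The formal self-adjointness of $M_\mu$ gives $\tilde\Delta A'G^*=|W|^2m\,(M_\mu G)^*$, and the Proposition follows.
\end{proof}

\subsection{The completeness relation for generic $b$}
\begin{theorem}
\label{complete}
For generic $b$, we have $\Omega\Omega^*=1$.
\end{theorem}

\begin{proof}
Let $\Pi=\Omega\Omega^*$. For $f,g\in\Fc$ we have $\ha{\Pi\bar g,\bar f}=\int\Vc f\,\overline{\Vc g}\,m\,d\la$, and $\Vc(X^\mu f)=M_\mu\Vc f$. By Lemma~\ref{in-E} and Proposition~\ref{symmetric},
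$$
\ha{\Pi X^\mu f,g}=\ha{\Pi f,X^\mu g}\qquad\text{for all } f,g\in\Fc\text{ and }\mu\in P_+.
$$
The same holds for the modular duals. All these exponentials map $\Fc$ onto itself. Hence the entire function
$$
\xi\longmapsto\ha{\Pi e^{2\pi(\xi,x)}f,\;e^{-2\pi(\bar\xi,x)}g}
$$
is constant on the group $bP+b^{-1}\tilde P$. This group is dense in $V$, so the function is constant on $V_\C$. Taking $\xi$ imaginary, we see that $\Pi$ commutes with all bounded functions of $x$.

In particular, $\Pi$ commutes with $\Phi$. It also commutes with $D$, and therefore with $D_0$. So it commutes with all bounded functions of $x$ and of $D_0^{-1}xD_0=x+p$. These act irreducibly on $L^2(V)$. Thus the nonzero projection $\Pi$ is a scalar, and $\Pi=1$.
\end{proof}

\subsection{Passage to arbitrary $b$}
\label{subsec-limit}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Let $b>0$, and choose generic $b(n)\to b$. We use the index $n$ for objects defined with the parameter $b(n)$. By~\eqref{estimate} and Montel's theorem, a subsequence of the families $\Psi^{(n)}_\la$ converges, weakly in $x$ and locally uniformly in $\la$. The limit $\Psi_\la$ is entire and $W$-invariant, and satisfies~\eqref{estimate}. By Section~\ref{subsec-spec}, it also satisfies the weak Toda equations and the dual Toda equations. Lemma~\ref{regularity} and Corollary~\ref{cor-reg} show that $\Psi$ is meromorphic in $x$, jointly with $\la$, and is regular for real $x$.

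Let $f\in\Fc$. By Proposition~\ref{cook}, we have $\Omega_n^*f\to\Omega^*f$ weakly. On the other hand, the functions $\Omega_n^*f=\Wc_n[f]/\overline{\cb^{(n)}}$ converge to $\Wc[f]/\overline\cb$ pointwise, and boundedly on bounded subsets of $C$. Hence $\Wc[f]=\overline\cb\,\Omega^*f$ on $C$.

By Proposition~\ref{intertwine}, the norms $\|h_j^{(n)}\Omega_n^*f\|\le\|H_j^{(n)}f\|$ are bounded. So the tails of the functions $\Omega_n^*f$ are uniformly small in $L^2$, and the convergence holds in norm. Theorem~\ref{complete} now gives $\|\Omega^*f\|=\|f\|$. Thus the isometry $\Omega$ is unitary.

By~\eqref{c-shift}, multiplication by $\overline\cb$ followed by $W$-invariant extension is a unitary equivalence $L^2(C)\to L^2(V,m)^W$. This proves part (1). The intertwining relations in part (2) are Propositions~\ref{cook} and~\ref{intertwine}. The formula $\Wc[f]=\overline\cb\,\Omega^*f$ determines $\Psi$, and in particular shows that it is unchanged by modular duality. The expansion in part (3) holds for every generic $b$ by Proposition~\ref{prop-Psi}.
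\end{proof}

\begin{thebibliography}{FFJMM09}

\bibitem[Che09]{Che09}
I.\,Cherednik. ``Whittaker limits of difference spherical functions.'' \emph{International Mathematics Research Notices} (2009); arXiv:0807.2155.

\bibitem[CO15]{CO15}
I.\,Cherednik, D.\,Orr. ``Nonsymmetric difference Whittaker functions.'' \emph{Mathematische Zeitschrift} 279 (2015); arXiv:1302.4094.

\bibitem[DFK21]{DFK21}
P.\,Di Francesco, R.\,Kedem. ``Macdonald duality and the proof of the quantum Q-system conjecture.'' arXiv:2112.09798 (2021).

\bibitem[DKM18]{DKM18}
S.\,Derkachov, K.\,Kozlowski, A.\,Manashov. ``On the separation of variables for the modular {\it XXZ} magnet and the lattice Sinh-Gordon models.'' arXiv:1806.04487 (2018).

\bibitem[Eti99]{Eti99}
P.\,Etingof. ``Whittaker functions on quantum groups and $q$-deformed Toda operators.'' \emph{American Mathematical Society Translations: Series 2} 194 (1999): 9--26.

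\bibitem[FFJMM09]{FFJMM09}
B.\,Feigin, E.\,Feigin, M.\,Jimbo, T.\,Miwa, E.\,Mukhin. ``Fermionic formulas for eigenfunctions of the difference Toda Hamiltonian.'' \emph{Letters in Mathematical Physics} 88 (2009): 39--77.

\bibitem[FG09]{FG09}
V.\,Fock, A.\,Goncharov. ``The quantum dilogarithm and representations of quantum cluster varieties.'' \emph{Inventiones Mathematicae} 175 (2009): 223--286.

\bibitem[FI13]{FI13}
I.\,Frenkel, I.\,Ip. ``Positive representations of split real quantum groups and future perspectives.'' \emph{International Mathematics Research Notices} (2013): rns288.

\bibitem[FKV01]{FKV01}
L.\,Faddeev, R.\,Kashaev, A.\,Volkov. ``Strongly coupled quantum discrete Liouville theory I: algebraic approach and duality.'' \emph{Communications in Mathematical Physics} 219 (2001): 199--219.

\bibitem[FT15]{FT15}
L.\,Takhtajan, L.\,Faddeev. ``The spectral theory of a functional-difference operator in conformal field theory.'' \emph{Izvestiya: Mathematics} 79 (2015): 388--410.

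\bibitem[GKV97]{GKV97}
V.\,Ginzburg, M.\,Kapranov, E.\,Vasserot. ``Residue construction of Hecke algebras.'' \emph{Advances in Mathematics} 128 (1997): 1--19.

\bibitem[HL46]{HL46}
G.\,Hardy, J.\,Littlewood. ``Notes on the theory of series (XXIV): a curious power-series.'' \emph{Proceedings of the Cambridge Philosophical Society} 42 (1946): 85--90.

\bibitem[H\"or90]{Hor90}
L.\,H\"ormander. \emph{An Introduction to Complex Analysis in Several Variables.} Third edition, North-Holland (1990).

\bibitem[Ip20]{Ip20}
I.\,Ip. ``Parabolic positive representations of $\mathcal U_q(\mathfrak g_\R)$.'' arXiv:2008.08589 (2020).

\bibitem[Kas01]{Kas01}
R.\,Kashaev. ``The quantum dilogarithm and Dehn twists in quantum Teichm\"uller theory.'' \emph{Integrable Structures of Exactly Solvable Two-Dimensional Models of Quantum Field Theory} (2001): 211--221.

\bibitem[KK90]{KK90}
B.\,Kostant, S.\,Kumar. ``$T$-equivariant $K$-theory of generalized flag varieties.'' \emph{Journal of Differential Geometry} 32 (1990): 549--603.

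\bibitem[KLS02]{KLS02}
S.\,Kharchev, D.\,Lebedev, M.\,Semenov-Tian-Shansky. ``Unitary representations of $U_q(\mathfrak{sl}(2,\R))$, the modular double and the multiparticle $q$-deformed Toda chain.'' \emph{Communications in Mathematical Physics} 225 (2002): 573--609.

\bibitem[Kos79]{Kos79}
B.\,Kostant. ``Quantization and representation theory.'' \emph{Representation Theory of Lie Groups} (1979): 287--316.

\bibitem[RS79]{RS79}
M.\,Reed, B.\,Simon. \emph{Methods of Modern Mathematical Physics III: Scattering Theory.} Academic Press (1979).

\bibitem[Sci16]{Sci16}
A.\,Sciarappa. ``Bethe/Gauge correspondence in odd dimension: modular double, non-perturbative corrections and open topological strings.'' arXiv:1606.01000 (2016).

\bibitem[Sem94]{Sem94}
M.\,Semenov-Tian-Shansky. ``Quantization of open Toda lattices.'' \emph{Dynamical Systems VII} (1994): 226--259.

\bibitem[Sev99]{Sev99}
A.\,Sevostyanov. ``Quantum deformation of Whittaker modules and the Toda lattice.'' \emph{Duke Mathematical Journal} 105 (2000): 211--238.

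\bibitem[SS17]{SS17}
G.\,Schrader, A.\,Shapiro. ``Continuous tensor categories from quantum groups I: algebraic aspects.'' arXiv:1708.08107 (2017).

\bibitem[SS18]{SS18}
G.\,Schrader, A.\,Shapiro. ``On $b$\,-Whittaker functions.'' arXiv:1806.00747 (2018).

\bibitem[SS25]{SS25}
G.\,Schrader, A.\,Shapiro. ``The algebraic modular functor conjecture in type $A_n$ quantum Teichm\"uller theory.'' arXiv:2509.03820 (2025).

\bibitem[Wal26]{Wal26}
N.\,Wallach. ``The spherical Whittaker Plancherel theorem and the quantum non-periodic Toda lattice.'' \emph{Journal of Lie Theory} 36 (2026): 307--338.

\end{thebibliography}

\end{document}
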